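\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ex}{ex}

\title[Sofic entropy along random permutations]{Sofic entropy, addition formulas and L\"uck approximation along random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the sofic entropy, along almost every sequence of random permutations, of every expansive action of a finitely generated free group by automorphisms of a totally disconnected compact group $X$. The topological entropy is the largest $f$-invariant of a closed invariant subgroup. The entropy of Haar measure is the $f$-invariant of $X$ if $X$ attains this maximum, and is $-\infty$ otherwise. Consequently the Juzvinski\u{\i} addition formula holds for sofic entropy whenever Haar measure on the kernel has finite entropy. The same proof gives L\"uck approximation for random permutations in every characteristic: over any field, a matrix over the free group algebra, evaluated at random $n\times n$ permutation matrices, has rank $n\rho-O(\sqrt n)$ with high probability, where $\rho$ is its inner rank.
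\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our starting point is a theorem of Bowen and Gutman \cite{BG14}.

\begin{thm}[Addition theorem for the $f$-invariant]\label{thm:BG}
Let a finitely generated free group act by automorphisms on a compact metrizable group $G$, and let $N\lhd G$ be closed and invariant. Assume that the actions on $G$, $N$ and $G/N$, with their Haar measures, have generating partitions of finite entropy. Assume also that $N$ is totally disconnected and that the cosets of some open normal subgroup of $N$ form a generating partition. Then
\[
f(G)=f(N)+f(G/N).
\]
\end{thm}

For the entropy of a single automorphism this formula goes back to Juzvinski\u{\i} \cite{Ju65}; for amenable groups see \cite{Li12}. The $f$-invariant \cite{Bo10a} is an averaged form of entropy. By \cite{Bo10c} it is the growth rate of the \emph{expected} number of finite models of an action on random permutations. Sofic entropy \cite{Bo10b,KL11} counts the models on a \emph{given} sequence of permutations, and it is much less well understood.

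Hayes \cite{Ha16} computed the sofic entropy of principal algebraic actions. Hayes, and Gaboriau and Seward \cite{GS19}, showed that the addition formula can fail for it. Gaboriau and Seward also expressed the topological sofic entropy of a group shift of finite type as a growth rate of periodic points, and gave conditions under which Haar measure attains it, in response to \cite[Problem 7.7]{KL11}. Along random permutations, sofic entropy has been computed for some parity-check shifts \cite{ABS23} and under a second moment hypothesis \cite{Sh23}.

Here we determine both the topological and the Haar sofic entropy of every group shift over a free group, abelian or not, along almost every sequence of permutations. The answer is given by $f$-invariants of subgroups (Theorem \ref{thm:main}). It yields an addition theorem for sofic entropy (Corollary \ref{cor:addition}): the formula can fail only if Haar measure on the kernel has no finite models.

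For linear shifts, counting periodic points means computing ranks of matrices over a finite field, and the problem becomes L\"uck approximation in positive characteristic. In characteristic zero, normalized ranks converge along every sofic approximation of a free group, and the limit is the inner rank \cite{Li93,Lu94,ES05,Ja19a}. Those proofs use spectral measures and do not apply in characteristic $p$, where the corresponding statement is one of the conjectures surveyed in \cite{Ja19b}. Theorem \ref{thm:rank} proves it for random permutations, with an error term that does not depend on the field. The closest result known to us is the rank formula of Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien \cite{CEGHR23} for sparse random matrices with prescribed degrees. It does not cover general matrices over the group algebra.

Both theorems follow from a count of the sections of a sheaf on a random cover of a graph (Theorem \ref{thm:sheaf}). Sheaves on graphs, the quantity $m(\cF)$ below, and the vector space case of Lemma \ref{lem:covers} are due to Friedman \cite{Fr15}, in a dual convention. We build the random cover one sheet at a time, following the scheme of Aizenman, Sims and Starr \cite{ASS03}. We remove correlations by pinning a few coordinates, as in \cite{Mo08,RT12}. These two devices were applied to ranks in \cite{ACGM20,CEGHR23}. The new point is that adding a sheet gives an exact identity, which bounds the increment by the Euler characteristic of a subsheaf, up to a small error. Hence no fixed-point equation has to be solved. The same identity proves Lemma \ref{lem:covers} for nonabelian groups, where Friedman's argument is not available.

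We do not treat connected compact groups, and we claim nothing about sofic approximations other than random ones.

\subsection*{Organization}
\S\ref{sec:f} contains the definitions and the main results. In \S\ref{sec:sheaves} we state Theorem \ref{thm:sheaf} and deduce Theorem \ref{thm:rank}. In \S\ref{sec:shifts} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:addition}. Theorem \ref{thm:sheaf} is proved in \S\ref{sec:key} and \S\ref{sec:proof}, and \S\ref{sec:examples} gives examples.

\section{The $f$-invariant and sofic entropy}\label{sec:f}

Throughout, $\Gamma$ is the free group on $s_1,\dots,s_r$ and $B(k)$ is its ball of radius $k$. For a finite partition $\cP$ of a probability-measure-preserving $\Gamma$-space, put
\[
F(\cP)=(1-2r)H(\cP)+\sum_{i=1}^r H(\cP\vee s_i\cP),
\]
where $H$ is Shannon entropy. If $\cP$ is generating, the \emph{$f$-invariant} of the action is $\inf_k F\big(\bigvee_{g\in B(k)}g\cP\big)$. It does not depend on $\cP$ \cite{Bo10a}.

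Let $K$ be a finite group, and let $\Gamma$ act on $K^\Gamma$ by $(gx)(h)=x(g^{-1}h)$. A \emph{group shift} is a closed invariant subgroup $X\le K^\Gamma$. Up to isomorphism, these are the expansive actions by automorphisms of totally disconnected compact groups. Theorem \ref{thm:BG} applies whenever $G$ and $G/N$ are group shifts. We write $\mu_X$ for Haar measure, $f(X)$ for its $f$-invariant, and $X_T$ for the group of restrictions of points of $X$ to $T\subset\Gamma$. Define
\[
f^+(X)=\sup\{f(Y): Y\le X \text{ is a closed invariant subgroup}\}\ \ge 0 .
\]

A tuple $\sigma\in\Sym(n)^r$ defines a right action of $\Gamma$ on $[n]=\{1,\dots,n\}$, by $vs_i=\sigma_i(v)$. The \emph{$k$-pattern} of $x\in K^{[n]}$ at $v$ is the map $g\mapsto x(vg)$ on $B(k)$. Let $\nu^k_x$ be its distribution for a uniformly random $v$, and let $\nu^k_X$ be the uniform distribution on $X_{B(k)}$. For a sequence $\Sigma=(\sigma_n)$ with $\sigma_n\in\Sym(n)^r$, set
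\begin{align*}
h_\Sigma(X)&=\inf_{k,\,\delta>0}\ \limsup_{n\to\infty}\frac1n\log\#\{x\in K^{[n]}:\nu^k_x(X_{B(k)})\ge1-\delta\},\\
h_\Sigma(X,\mu_X)&=\inf_{k,\,\delta>0}\ \limsup_{n\to\infty}\frac1n\log\#\{x\in K^{[n]}:\|\nu^k_x-\nu^k_X\|_{TV}\le\delta\}.
\end{align*}
When $\Sigma$ is a sofic approximation, these are the topological sofic entropy of $X$ and the sofic entropy of Haar measure \cite{Bo10b,KL11}. The phrase ``almost every $\Sigma$'' refers to independent uniformly random $\sigma_n$. Almost every $\Sigma$ is a sofic approximation.

\begin{thm}\label{thm:main}
For almost every $\Sigma$, the following hold simultaneously for all group shifts $X$.
\begin{enumerate}
\item $h_\Sigma(X)=f^+(X)$, and the supremum defining $f^+(X)$ is attained.
\item $h_\Sigma(X,\mu_X)=f(X)$ if $f(X)=f^+(X)$, and $h_\Sigma(X,\mu_X)=-\infty$ otherwise.
\end{enumerate}
\end{thm}

Thus Haar measure has maximal entropy as soon as it has finite models at all.

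\begin{cor}[Addition theorem for sofic entropy]\label{cor:addition}
Almost every $\Sigma$ has the following property. Let $G$ be a group shift and let $N\lhd G$ be a closed invariant subgroup with $h_\Sigma(N,\mu_N)\neq-\infty$. Then $G/N$ is a group shift, and
\begin{align*}
h_\Sigma(G)&=h_\Sigma(N)+h_\Sigma(G/N),\\
h_\Sigma(G,\mu_G)&=h_\Sigma(N,\mu_N)+h_\Sigma(G/N,\mu_{G/N}).
\end{align*}
\end{cor}

Now let $\Bbbk$ be a field and $M$ a $c\times d$ matrix over $\Bbbk\Gamma$. The \emph{inner rank} $\rho(M)$ is the least $\rho$ such that $M$ is a product of a $c\times\rho$ and a $\rho\times d$ matrix over $\Bbbk\Gamma$. A tuple $\sigma\in\Sym(n)^r$ makes $\Bbbk^{[n]}$ a left $\Bbbk\Gamma$-module, by $(gx)(v)=x(vg)$. It therefore turns $M$ into a $cn\times dn$ matrix $\sigma(M)$ over $\Bbbk$. Clearly $\rank\sigma(M)\le n\rho(M)$.

\begin{thm}\label{thm:rank}
Let $M$ be a matrix over $\Bbbk\Gamma$ with $d$ columns whose entries are supported in $B(k)$. There is a constant $C$, depending only on $r,d,k$, such that for uniformly random $\sigma\in\Sym(n)^r$ and all $\tau\ge1$,
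\[
\PP\big(\rank\sigma(M)<n\rho(M)-C\tau\sqrt n\,\big)\le e^{-\tau^2}.
\]
In particular $\frac1n\rank\sigma_n(M)\to\rho(M)$ for almost every $\Sigma$.
\end{thm}

\section{Sheaves on graphs}\label{sec:sheaves}

We treat two settings together. In the first, an \emph{object} is a finite group and its \emph{length} is $\ell(A)=\log|A|$. In the second, an object is a finite-dimensional vector space over a fixed field and $\ell(A)=\dim A$. In both, $\ell(A)=\ell(\ker\phi)+\ell(\phi A)$ for every morphism $\phi$ defined on $A$.

\begin{defn}
Let $D$ be a finite directed graph, with loops and multiple edges allowed. Write $e^-$ and $e^+$ for the initial and terminal vertices of an edge $e$. A \emph{sheaf} $\cF$ on $D$ consists of objects $\cF_u$ and $\cF_e$ for the vertices and edges, together with morphisms $a_e:\cF_{e^-}\to\cF_e$ and $b_e:\cF_{e^+}\to\cF_e$. Put $L(\cF)=\sum_u\ell(\cF_u)+\sum_e\ell(\cF_e)$.

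A \emph{section} is an element $x\in\prod_u\cF_u$ with $a_ex_{e^-}=b_ex_{e^+}$ for every $e$. This common value is the value of $x$ on $e$. The sections form an object $S(\cF)$.

By a \emph{subsheaf} we mean a family $W$ of subobjects $W_u\le\cF_u$ such that $a_eW_{e^-}=b_eW_{e^+}$ for every $e$. We write $W_e$ for this common image, regard $W$ as a sheaf, and put
\[
\chi(W)=\sum_u\ell(W_u)-\sum_e\ell(W_e).
\]
\end{defn}

Imposing the condition at one edge $e$ lowers the length by at most $\ell(\cF_e)$. For groups, this is because the diagonal has index $|\cF_e|$ in $\cF_e\times\cF_e$. Applied to a subsheaf, this gives
\begin{equation}\label{eq:lower}
\ell(S(\cF))\ge\ell(S(W))\ge\chi(W).
\end{equation}
If $A\le S(\cF)$ is a subobject, its images in the objects $\cF_u$ form a subsheaf, which we denote by $\langle A\rangle$.

A family $\sigma=(\sigma_e)$ of permutations of $[n]$ defines an $n$-fold cover $D^\sigma$. Its vertices are the pairs $(u,i)$, and it has an edge $(e,i)$ from $(e^-,i)$ to $(e^+,\sigma_e(i))$. We call $i$ the \emph{index} of $(u,i)$. Let $\cF^\sigma$ be the pullback of $\cF$ to $D^\sigma$.

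The \emph{rose} is the graph with one vertex and $r$ loops. A sheaf on it is given by morphisms $a_i,b_i:V\to E_i$, and a subsheaf is a single subobject $W\le V$ with $a_iW=b_iW$ for all $i$. For a sheaf on the rose define
\[
m(\cF)=\max\{\chi(W):W\text{ is a subsheaf of }\cF\}\ \ge0 .
\]
The following theorem is the technical core of the paper.

\begin{thm}\label{thm:sheaf}
Let $\cF$ be a sheaf on the rose and $L=L(\cF)$. Then $\ell(S(\cF^\sigma))\ge n\,m(\cF)$ for every $\sigma\in\Sym(n)^r$. There is a constant $C_r$ such that, for uniformly random $\sigma$ and all $\tau>0$,
\[
\PP\Big(\ell(S(\cF^\sigma))>n\,m(\cF)+(C_r+\tau)L\sqrt n\Big)\le e^{-\tau^2/8}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:rank} from Theorem \ref{thm:sheaf}]
Assume $k\ge1$, put $B=B(k)$, and write $M=\sum_{g\in B}M_gg$ with matrices $M_g$ over $\Bbbk$. Define a sheaf $\cF$ on the rose by
\[
V=\Big\{\xi\in(\Bbbk^d)^B:\sum_gM_g\xi(g)=0\Big\},\qquad E_i=(\Bbbk^d)^{B\cap s_i^{-1}B},
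\]
and
\begin{equation}\label{eq:ab}
(a_i\xi)(g)=\xi(s_ig),\qquad (b_i\xi)(g)=\xi(g)\qquad(g\in B\cap s_i^{-1}B).
\end{equation}
Then $L(\cF)\le(r+1)d|B|$.

Let $U$ be a left $\Bbbk\Gamma$-module. An element of $V\otimes U$ is a map $y:B\to U^d$ with $\sum_gM_gy(g)=0$. It satisfies
\begin{equation}\label{eq:module}
(a_i\otimes1)y=(b_i\otimes s_i)y\qquad(1\le i\le r)
\end{equation}
exactly when $y(g)=g\,y(1)$ for all $g\in B$, by induction on word length. So the solutions of \eqref{eq:module} correspond to the kernel of $M$ on $U^d$. Taking $U=\Bbbk^{[n]}$ gives $\ker\sigma(M)\cong S(\cF^\sigma)$. It remains to show that $m(\cF)=d-\rho(M)$.

Since $\dim\ker\sigma(M)\ge n(d-\rho(M))$ for every $\sigma$, Theorem \ref{thm:sheaf} gives $m(\cF)\ge d-\rho(M)$. For the converse we use the theorem of Cohn and Lewin that $\Bbbk\Gamma$ embeds in a division ring $\cD$ over which every matrix has rank equal to its inner rank \cite{Le69}, \cite[Chapter 7]{Co06}. Take $U=\cD$. The solutions of \eqref{eq:module} then form a right $\cD$-vector space of dimension $d-\rho(M)$. If $W$ is a subsheaf, then on $W\otimes\cD$ the system \eqref{eq:module} has $\dim W$ unknowns and $\sum_i\dim a_iW$ equations. Hence $d-\rho(M)\ge\chi(W)$.
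\end{proof}

\section{Group shifts}\label{sec:shifts}

Let $X\le K^\Gamma$ be a group shift, $k\ge1$ and $B=B(k)$. Define a sheaf $\cF_k$ on the rose by $V=X_B$, $E_i=X_{B\cap s_i^{-1}B}$ and the formulas \eqref{eq:ab}. All the maps $a_i,b_i$ are onto. Let $X^{(k)}\supset X$ be the group shift consisting of the points all of whose translates restrict to elements of $X_B$.

The sections of $\cF_k^\sigma$ correspond to the $x\in K^{[n]}$ all of whose $k$-patterns lie in $X_B$. In the same way, the sections over the Cayley tree of $\Gamma$ correspond to the points of $X^{(k)}$. We will use the following \emph{extension property}: for any subsheaf, a section over a subtree extends to any larger tree. Indeed it extends across one edge at a time, because $a_iW=b_iW$.

Haar measure restricts to the uniform measure on each finite group $X_T$. So $f(X)=\inf_kF_k(X)$, where
\[
F_k(X)=(1-2r)\log|X_B|+\sum_i\log|X_{B\cup s_iB}|.
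\]
We also put $\chi_k(X)=\log|X_B|-\sum_i\log|X_{B\cap s_iB}|$. This is the value of $\chi$ on the whole sheaf $\cF_k$.

\begin{lem}\label{lem:markov}
We have $\chi_k(X)\ge F_k(X)\ge\chi_{k+1}(X)$, so both sequences decrease to $f(X)$. If $X=X^{(k)}$ then $f(X)=\chi_k(X)$. If $f(X)>-\infty$ then $X=X^{(k)}$ for all large $k$.
\end{lem}

\begin{proof}
The group $X_{B\cup s_iB}$ embeds in the fiber product of $X_B$ and $X_{s_iB}$ over $X_{B\cap s_iB}$. The difference $\chi_k-F_k$ is the sum of the logarithms of these $r$ indices. The group $X_{B(k+1)}$ embeds in the fiber product over $X_B$ of the $2r$ groups $X_{B\cup s_i^{\pm1}B}$. Since $B(k+1)\cap s_iB(k+1)=B\cup s_iB$, the difference $F_k-\chi_{k+1}$ is the logarithm of this index. So each difference is zero or at least $\log2$.

If $X=X^{(k)}$, the extension property shows that all these indices equal $1$. The same holds at all larger radii, so $f(X)=\chi_k(X)$. Conversely, if all the indices at radius $k$ equal $1$, then $X^{(k)}=X^{(k+1)}$. When $f(X)>-\infty$ this happens for all large $k$, and $X=\bigcap_kX^{(k)}$.
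\end{proof}

\begin{lem}\label{lem:mf}
We have $m(\cF_k)=f^+(X^{(k)})$. These numbers decrease to $f^+(X)$, and the supremum defining $f^+(X)$ is attained.
\end{lem}

\begin{proof}
If $Y\le X^{(k)}$ is closed and invariant, then $Y_B$ is a subsheaf and $\chi(Y_B)=\chi_k(Y)\ge f(Y)$. Conversely, let $W$ be a subsheaf, and let $Y$ consist of the points all of whose translates restrict to elements of $W$. By the extension property $Y_B=W$. So $Y=Y^{(k)}$ and $f(Y)=\chi(W)$. This proves the first statement.

Choose $Y_k\le X^{(k)}$ with $f(Y_k)=m(\cF_k)$. Along a subsequence, $(Y_k)_{B(l)}$ is eventually constant for every $l$. These constant values are the restrictions of a closed invariant subgroup $Y\le X$. For each $l$ and all large $k$ in the subsequence, $\chi_l(Y)=\chi_l(Y_k)\ge m(\cF_k)$. Hence $f(Y)\ge\inf_km(\cF_k)\ge f^+(X)$.
\end{proof}

Almost every $\Sigma$ has the following three properties.
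\begin{enumerate}
\item[(a)] For every sheaf $\cF$ of finite groups on the rose, $\frac1n\ell(S(\cF^{\sigma_n}))\to m(\cF)$.
\item[(b)] For every $R$, the proportion of $v\in[n]$ for which $g\mapsto vg$ is injective on $B(R)$ tends to $1$.
\item[(c)] Let $\cQ$ be a partition of a group shift $X$ that depends on finitely many coordinates and has $F(\cQ)<0$. Then there is $\delta>0$ such that, for all large $n$, no labeling $[n]\to\cQ$ has the following property: for every $i$, the distribution of the pair of labels at $v$ and $vs_i$ is within $\delta$ of the joint distribution of $\cQ$ and $s_i\cQ$.
\end{enumerate}
Property (a) follows from Theorem \ref{thm:sheaf} and the Borel--Cantelli lemma. Property (b) says that $\Sigma$ is a sofic approximation. For (c), the expected number of such labelings is at most $\exp\big(n(F(\cQ)+\eta(\delta))+o(n)\big)$, where $\eta(\delta)\to0$ as $\delta\to0$ \cite{Bo10c}, so Borel--Cantelli applies again. Each property involves only countably many finite pieces of data. For the rest of this section fix $\Sigma$ satisfying (a)--(c).

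Given a sheaf on the rose and a set $J$ of edges of the cover defined by $\sigma_n$, let $S(J)\le V^{[n]}$ be the subgroup defined by the conditions at the edges in $J$. The next lemma will supply models of Haar measure.

\begin{lem}\label{lem:pairs}
Let $\cF$ be a sheaf of finite groups on the rose. Assume that all $a_i,b_i$ are onto and that $m(\cF)=\ell(V)-\sum_i\ell(E_i)$. For each $\varepsilon\in(0,1)$ and all large $n$ there is a set $J_n$, omitting at most $2r\varepsilon n$ edges, such that evaluation at $(v,w)$ maps $S(J_n)$ onto $V\times V$ for all but $o(n^2)$ pairs $(v,w)$.
\end{lem}

\begin{proof}
List the edges of the cover as $e_1,\dots,e_{rn}$. The index of $S(\{e_1,\dots,e_j\})$ in $S(\{e_1,\dots,e_{j-1}\})$ is an integer that is at most $|\cF_{e_j}|$. Let $I$ be the set of edges for which equality holds. By (a) and the hypothesis on $m(\cF)$, the logarithms of these indices sum to $n\sum_i\ell(E_i)-o(n)$. So $I$ omits $o(n)$ edges.

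Dropping earlier conditions can only increase such an index. Hence $[V^{[n]}:S(J)]=\prod_{e\in J}|\cF_e|$ for every $J\subset I$. For $J,J'\subset I$ it follows that
\[
|S(J)S(J')|=\frac{|S(J)|\,|S(J')|}{|S(J\cup J')|}=|S(J\cap J')|,
\]
and therefore $S(J\cap J')=S(J)S(J')$. Consequently
\begin{equation}\label{eq:generate}
S(J)\text{ is generated by $S(I)$ and the groups $S(I\setminus\{e\})$, }e\in I\setminus J.
\end{equation}

Fix $R$. Consider a pair $(v,w)$ such that $g\mapsto vg$ and $g\mapsto wg$ are injective on $B(R)$ and have disjoint images. By (b), all but $o(n^2)$ pairs are of this kind. Let $\pi:V^{[n]}\to V\times V$ be evaluation at $(v,w)$. For a proper subgroup $U<V\times V$ containing $\pi S(I)$, put
\[
J_U=\{e\in I:\pi S(I\setminus\{e\})\not\subset U\}.
\]
By \eqref{eq:generate}, $\pi S(J_U)\subset U$. We claim that $|J_U|\ge R$. Otherwise the components of $v$ and $w$ in the graph with edge set $J_U$ are disjoint trees. The extension property then gives $\pi S(J_U)=V\times V$, a contradiction.

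Form $J$ by deleting each edge of $I$ independently with probability $\varepsilon$. If $\pi S(J)=U$ is a proper subgroup, then $U\supset\pi S(I)$ and no edge of $J_U$ was deleted. So $\pi S(J)$ is proper with probability at most $c(1-\varepsilon)^R$, where $c$ is the number of subgroups of $V\times V$. Since $R$ is arbitrary, the expected proportion of pairs at which evaluation is not onto tends to $0$. With probability tending to $1$, the set $J$ omits at most $2r\varepsilon n$ edges. Some outcome therefore has both required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:sheaf}]
(1) Fix $k$ and $A\subset[n]$. The $x\in K^{[n]}$ whose $k$-patterns outside $A$ lie in $X_{B(k)}$ form a group. It contains $S(\cF_k^{\sigma_n})$ with index at most $|K|^{|B(k)||A|}$. Sum over the sets $A$ with $|A|\le\delta n$, let $\delta\to0$, and use (a). This gives $h_\Sigma(X)=\inf_km(\cF_k)$, and Lemma \ref{lem:mf} completes the proof of (1).

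(2) Suppose first that $f(Y)>f(X)$ for some closed invariant $Y\le X$. Choose $k$ with $F_k(Y)>F_k(X)$ and put $B=B(k)$. Let $\cQ$ partition $X$ according to the left coset of $Y_B$ that contains $x|_B$. Then $H(\cQ)=\log[X_B:Y_B]$. The atom of $\cQ\vee s_i\cQ$ containing $x$ is determined by the left coset of $Y_{B\cup s_iB}$ containing $x|_{B\cup s_iB}$. Hence
\[
F(\cQ)\le F_k(X)-F_k(Y)<0 .
\]
Any $x\in K^{[n]}$ with $\nu_x^{k+1}$ close enough to $\nu_X^{k+1}$ would give a labeling excluded by (c). So $h_\Sigma(X,\mu_X)=-\infty$.

Now suppose that $f(X)=f^+(X)$. By (1), $h_\Sigma(X,\mu_X)\le h_\Sigma(X)=f(X)$. By Lemmas \ref{lem:markov} and \ref{lem:mf}, for all large $k$ we have $X=X^{(k)}$ and
\[
m(\cF_k)=f(X)=\chi_k(X).
\]
Fix such a $k$ and $\delta>0$. Apply Lemma \ref{lem:pairs} to $\cF_k$ with a small $\varepsilon$, and let $y$ be uniform in $S(J_n)$. For all but $o(n^2)$ pairs, $y_v$ and $y_w$ are independent and uniform in $V=X_{B(k)}$. By Chebyshev's inequality, for large $n$ at least half of the elements of $S(J_n)$ have empirical distribution within $\delta/2$ of $\nu_X^k$. Also $|S(J_n)|\ge e^{n\chi_k(X)}=e^{nf(X)}$.

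To each $y\in S(J_n)$ associate $x\in K^{[n]}$, given by $x(v)=y_v(1)$. The $k$-pattern of $x$ at $v$ equals $y_v$ unless $v$ is within distance $k$ of an endpoint of an omitted edge. There are at most $\varepsilon'n$ such vertices, where $\varepsilon'=4r\varepsilon|B(k)|$. So the map $y\mapsto x$ is at most $|V|^{\varepsilon'n}$-to-one. If $\varepsilon'\le\delta/2$, we obtain at least $\frac12e^{nf(X)}|V|^{-\varepsilon'n}$ points $x$ with $\|\nu_x^k-\nu_X^k\|_{TV}\le\delta$. Letting $\varepsilon\to0$ shows that $h_\Sigma(X,\mu_X)\ge f(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:addition}]
By Theorem \ref{thm:main}, $f(N)=f^+(N)\ge0$. By Lemma \ref{lem:markov}, $N=N^{(k)}$ for some $k$. The natural equivariant homomorphism $G\to(G_{B(k)}/N_{B(k)})^\Gamma$ therefore has kernel $N$, so $G/N$ is a group shift.

For a closed invariant $Y\le G$, Theorem \ref{thm:BG} gives
\[
f(Y)=f(Y\cap N)+f(YN/N)\le f(N)+f^+(G/N).
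\]
Equality holds when $Y$ is the preimage of a subgroup attaining $f^+(G/N)$. Thus $f^+(G)=f(N)+f^+(G/N)$. Also $f(G)=f(N)+f(G/N)$. In particular, $f(G)=f^+(G)$ if and only if $f(G/N)=f^+(G/N)$. Both formulas now follow from Theorem \ref{thm:main}.
\end{proof}

\section{A key lemma}\label{sec:key}

In this section $\cF$ is a sheaf on an arbitrary finite directed graph $D$ with $q\ge1$ edges, and $L=L(\cF)$. Let $\sigma$ be uniform in $\Sym(j)^q$. For $0\le t\le j$, let $S_{j,t}$ be the object of sections of $\cF^\sigma$ that are trivial at every vertex of index at most $t$. Put
\[
N_{j,t}=\E\,\ell(S_{j,t}),\qquad N_j=N_{j,0}.
\]

\begin{lem}\label{lem:key}
There is a constant $C_q$ such that, whenever $T\ge1$ and $2(T+q)\le n_0<n$,
\[
N_n-N_{n_0}\le\frac1T\sum_{t=0}^{T-1}\ \sum_{j=n_0+1}^{n}\frac{\E\,\chi(\langle S_{j,t}\rangle)}{j}
+C_qL\Big(\frac nT+\frac{nT}{n_0}\Big).
\]
\end{lem}

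\begin{proof}
For $t<j$ define
\[
\alpha_{j,t}=\sum_u\E\,\ell\big(\langle S_{j,t}\rangle_{(u,j)}\big),\qquad
\beta_{j,t}=\sum_e\E\,\ell\big(\langle S_{j,t}\rangle_{(e,j)}\big).
\]
Both lie in $[0,L]$. The law of $\sigma$ is invariant under simultaneous conjugation. So these expectations do not change if the pinned indices $1,\dots,t$ are replaced by any $t$ indices, and the observed index $j$ by any unpinned one. A vertex of index at most $t$, and an edge leaving it, contribute nothing to $\chi(\langle S_{j,t}\rangle)$. Hence
\begin{equation}\label{eq:chi}
\E\,\chi(\langle S_{j,t}\rangle)=(j-t)(\alpha_{j,t}-\beta_{j,t}).
\end{equation}

Fix $t<T$ and $j\ge n_0$. We add one sheet to the cover. Choose indices $i_e\in[j+1]$, one for each edge of $D$, uniformly and independently of each other and of $\sigma$. If $i_e\le j$, set
\[
\sigma'_e(i_e)=j+1,\qquad\sigma'_e(j+1)=\sigma_e(i_e).
\]
If $i_e=j+1$, set $\sigma'_e(j+1)=j+1$. Let $\sigma'_e$ agree with $\sigma_e$ elsewhere. Then $\sigma'$ is uniform in $\Sym(j+1)^q$. We use it to define $S_{j+1,t}$.

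Call the edges $(e,i_e)$ of $D^\sigma$ with $i_e\le j$ the \emph{chosen} edges. In $D^{\sigma'}$, each chosen edge is replaced by two edges, which join its two endpoints to vertices of index $j+1$. Therefore the elements of $S_{j+1,t}$ that are trivial at all vertices of index $j+1$ correspond exactly to the elements of $S_{j,t}$ that are trivial on all chosen edges. Let $A$ be the joint image of $S_{j+1,t}$ at the vertices of index $j+1$. Let $A'$ be the joint image of $S_{j,t}$ on the chosen edges. We have shown that
\begin{equation}\label{eq:identity}
\ell(S_{j+1,t})-\ell(A)=\ell(S_{j,t})-\ell(A').
\end{equation}

A joint image embeds in the product of the separate images, so $\E\,\ell(A)\le\alpha_{j+1,t}$. We need a lower bound for $\ell(A')$. Except with probability at most $q(t+q)/j$, the $i_e$ are distinct and lie in $\{t+1,\dots,j\}$. Condition on such a choice, and order the edges of $D$. Then $\ell(A')$ is a sum over $e$. The term for $e$ is the length of the image on $(e,i_e)$ of those elements of $S_{j,t}$ that are trivial on the earlier chosen edges. This term can only decrease if we require triviality at all vertices with the $q-1$ indices $i_{e'}$, $e'\neq e$. By conjugation invariance, and since $\beta_{j,t}$ decreases in $t$,
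\[
\E\,\ell(A')\ge\beta_{j,t+q}-Lq(t+q)/j .
\]
Taking expectations in \eqref{eq:identity} gives
\[
N_{j+1,t}-N_{j,t}\le\alpha_{j+1,t}-\beta_{j,t+q}+Lq(T+q)/n_0 .
\]

Sum over $n_0\le j<n$. Shifting the first index of $\beta$ by one costs at most $L$. Also $N_n\le N_{n,t}+TL$ and $N_{n_0,t}\le N_{n_0}$. So
\[
N_n-N_{n_0}\le\sum_{j=n_0+1}^n(\alpha_{j,t}-\beta_{j,t+q})+L(T+1)+nLq(T+q)/n_0 .
\]
Now average over $0\le t<T$. For each $j$ the sum $\sum_{t<T}(\beta_{j,t}-\beta_{j,t+q})$ telescopes and is at most $qL$. Replacing $\beta_{j,t+q}$ by $\beta_{j,t}$ therefore costs at most $nqL/T$. Finally, \eqref{eq:chi} gives
\[
\alpha_{j,t}-\beta_{j,t}\le\frac{\E\,\chi(\langle S_{j,t}\rangle)}{j}+\frac{TL}{n_0}.
\]
All the error terms are bounded as stated.
\end{proof}

\section{Proof of Theorem \ref{thm:sheaf}}\label{sec:proof}

To use the key lemma we need to bound $\chi$ on the subsheaves of a cover.

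\begin{lem}\label{lem:covers}
Let $\cF$ be a sheaf on the rose and $\sigma\in\Sym(n)^r$. Every subsheaf $W$ of $\cF^\sigma$ satisfies $\chi(W)\le n\,m(\cF)$.
\end{lem}

Call a finite cover of the rose \emph{regular} if its deck group is transitive on vertices. Every connected finite cover is covered by a regular one, and pulling a subsheaf back does not change the ratio of $\chi$ to the number of vertices.

\begin{proof}[Proof for vector spaces, following \cite{Fr15}]
Treating the components separately and pulling back, we may assume that the cover is regular. For an arbitrary family $U=(U_v)$ of subspaces of $V$, put
\[
\ex(U)=\sum_v\dim U_v-\sum_e\dim(a_eU_{e^-}+b_eU_{e^+}).
\]
This equals $\chi(U)$ when $U$ is a subsheaf. It satisfies
\[
\ex(U+U')+\ex(U\cap U')\ge\ex(U)+\ex(U').
\]
So $\ex$ has a unique smallest maximizer. This maximizer is invariant under the deck group, hence constant, with some value $U\le V$.

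Fix $i$. Put $I=a_iU\cap b_iU$ and $U'=U\cap a_i^{-1}I\cap b_i^{-1}I$. The codimension of $U'$ in $U$ is at most $\dim(a_iU+b_iU)-\dim I$, while $a_iU'+b_iU'\subset I$. So the constant family $U'$ is also a maximizer. Hence $U'=U$, that is, $a_iU=b_iU$. Thus $U$ is a subsheaf on the rose, and $\chi(W)\le n\chi(U)\le n\,m(\cF)$.
\end{proof}

The displayed inequality for $\ex$ is not available for nonabelian groups. There we use the key lemma a second time.

\begin{proof}[Proof for finite groups]
Let $P$ be the set of probability vectors $p$ on the subgroups of $V$ such that, for each $i$, the groups $a_iU$ and $b_iU$ have the same distribution when $U$ has distribution $p$. It is a polytope with rational vertices. Define linear functions on it by
\[
\chi(p)=\sum_Up(U)\Big(\ell(U)-\sum_i\ell(a_iU)\Big),\qquad \ell(p)=\sum_Up(U)\ell(U).
\]
If $W$ is a subsheaf on an $n$-fold cover, the empirical distribution $p_W$ of the groups $W_v$ lies in $P$, and $\chi(W)=n\chi(p_W)$. Every rational point of $P$ arises in this way. Indeed, take a finite set of vertices labeled by subgroups in the given proportions, and for each $i$ match the vertices whose label has a given image under $a_i$ with those whose label has that image under $b_i$.

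Let $m^*$ be the maximum of $\chi$ on $P$, and let $\ell^*$ be the minimum of $\ell$ among the maximizers. We must show that $m^*\le m(\cF)$. Both values are attained at one vertex of $P$. So some cover $D$ carries a subsheaf $W$ with $\chi(p_W)=m^*$ and $\ell(p_W)=\ell^*$. By extremality, every component of $D$ has the same two values. We may therefore assume that $D$ is regular. The translates $W^\gamma$ of $W$ under the deck group are subsheaves with the same distribution $p_W$.

Let $U\le V$ be generated by all the groups $W_v$. The collections $\{a_iW_v\}_v$ and $\{b_iW_v\}_v$ coincide, so $a_iU=b_iU$. Thus $U$ is a subsheaf on the rose. Let $U_D$ be its pullback to $D$. At every vertex $v$ of $D$, the group $U$ is generated by the groups $W^\gamma_v$. We will show that $\chi(U)\ge m^*$.

Let $Y$ be one of the sheaves $W^\gamma$ or $U_D$. Apply Lemma \ref{lem:key} to $Y$ on the base graph $D$, with $T=\lceil n^{1/2}\rceil$, $n_0=\lceil n^{3/4}\rceil$ and $n\to\infty$. Write $\widehat Y=\langle S_{j,t}\rangle$ for the subsheaf generated by the pinned sections of $Y^\sigma$. Let $\E_n$ denote the average over $0\le t<T$, $n_0<j\le n$ and $\sigma$. This averaging does not depend on $Y$. Each $D^\sigma$ is a cover of the rose with $j|D|$ vertices, where $|D|$ is the number of vertices of $D$. Since $Y$ contains some $W^\gamma$, \eqref{eq:lower} gives $N_n\ge n|D|m^*$. Also $N_{n_0}=o(n)$. Hence
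\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}\E_n\,\chi(p_{\widehat Y})\ge m^*.
\end{equation}

First take $Y=W^\gamma$. By \eqref{eq:liminf}, every limit point of the vectors $\E_n\,p_{\widehat Y}\in P$ maximizes $\chi$. So $\liminf_n\E_n\,\ell(p_{\widehat Y})\ge\ell^*$. But $\widehat Y$ is contained in the pullback of $W^\gamma$, whose average length is exactly $\ell^*$. Passing to a proper subgroup lowers the length by at least $\log2$. So the expected proportion of vertices at which $\widehat Y$ differs from the pullback of $W^\gamma$ tends to $0$.

Now take $Y=U_D$. The subsheaf $\widehat{U_D}$ contains every $\widehat{W^\gamma}$. By the previous paragraph, it equals $U$ at an expected proportion of vertices that tends to $1$. Thus $\E_n\,\chi(p_{\widehat{U_D}})\to\chi(U)$, and \eqref{eq:liminf} gives $\chi(U)\ge m^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sheaf}]
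Put $m=m(\cF)$. The lower bound is \eqref{eq:lower}, applied to the pullback of a subsheaf attaining $m$.

For large $n$, apply Lemma \ref{lem:key} on the rose with $n_0=\lfloor n/2\rfloor$ and $T=\lfloor\sqrt n\rfloor$. By Lemma \ref{lem:covers} we have $\chi(\langle S_{j,t}\rangle)\le jm$. Therefore
\[
N_n-nm\le N_{n_0}-n_0m+C'_rL\sqrt n .
\]
Iterating this, and using $N_n\le nL$ for bounded $n$, we get $N_n\le nm+C_rL\sqrt n$ for all $n$.

Finally, reveal the values $\sigma_i(v)$ one at a time. Two possible outcomes of one step can be coupled so that the resulting tuples differ by a transposition in $\sigma_i$. This changes two edges, so it changes $\ell(S(\cF^\sigma))$ by at most $2\ell(E_i)$. The squares of these bounds sum to at most $4nL^2$. By Azuma's inequality, $\ell(S(\cF^\sigma))$ exceeds its mean by $\tau L\sqrt n$ with probability at most $e^{-\tau^2/8}$.
\end{proof}

\section{Examples}\label{sec:examples}

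Throughout this section $\Sigma$ is typical and $r\ge2$.

\subsection{The Ornstein--Weiss example}
Let $r=2$, let $G=(\Z/2\Z)^\Gamma$, and let $N$ be the subgroup of constant functions. Ornstein and Weiss \cite{OW87} observed that $G/N\cong(\Z/2\Z\times\Z/2\Z)^\Gamma$. Both sofic entropies of $G$ equal $\log2$, and both sofic entropies of $G/N$ equal $\log4$. Here $f(N)=-\log2$ and $f^+(N)=0$. So $h_\Sigma(N)=0$ and $h_\Sigma(N,\mu_N)=-\infty$, and both formulas of Corollary \ref{cor:addition} fail. The hypothesis on $N$ therefore cannot be dropped.

\subsection{Linear shifts}
Let $M=\sum_gM_gg$ be a matrix over $\F_p\Gamma$ with $d$ columns, and put
\[
X_M=\Big\{x\in(\F_p^d)^\Gamma:\sum_gM_gx(hg)=0\text{ for all }h\in\Gamma\Big\}.
\]
For large $k$, the sections of $\cF_k^\sigma$ are exactly the elements of $\ker\sigma(M)$. So Theorem \ref{thm:rank} and the proof of Theorem \ref{thm:main}(1) give
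\[
h_\Sigma(X_M)=(d-\rho(M))\log p .
\]

For instance, let $M$ be a single nonzero element of $\F_p\Gamma$. Then $\rho(M)=1$, so $\sigma(M)$ has a kernel of dimension $O(\sqrt n)$ with high probability, and $h_\Sigma(X_M)=0$. Bowen and Gutman \cite[\S7.3]{BG14} showed that convolution by $M$ maps $\F_p^\Gamma$ onto itself and that $f(X_M)=0$. Hence $f(X_M)=f^+(X_M)$. Haar measure on $X_M$ has sofic entropy $0$, and the addition formula holds for this convolution map.

\subsection{Homology of random covers}
Let $Z$ be a finite connected CW complex with a homomorphism $\pi_1(Z)\to\Gamma$. Let $c_i$ be the number of $i$-cells, and let $\partial_i$ be the boundary matrices of the associated chain complex of free $\Bbbk\Gamma$-modules. A uniformly random $\sigma\in\Sym(n)^r$ determines an $n$-fold cover $Z^\sigma$. By Theorem \ref{thm:rank}, with high probability
\[
\dim_\Bbbk H_i(Z^\sigma;\Bbbk)=n\big(c_i-\rho(\partial_i)-\rho(\partial_{i+1})\big)+O(\sqrt n).
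\]
So the normalized mod $p$ Betti numbers of these covers converge, and their limits are integers.

\subsection{Lifted parity-check codes}
Let $(b_{ij})$ be a $c\times d$ matrix of nonnegative integers. Form a $cn\times dn$ matrix over $\Bbbk$ whose $(i,j)$ block is a sum of $b_{ij}$ uniformly random permutation matrices, all of them independent. This matrix is $\sigma(M)$, where $M_{ij}$ is a sum of $b_{ij}$ free generators and no generator is used twice.

Let $\nu$ be the largest number of nonzero entries of $(b_{ij})$ with no two in one row or column. By K\"onig's theorem, $\nu$ rows and columns cover all nonzero entries, so $\rho(M)\le\nu$. Sending the generators to independent commuting variables gives a matrix with a nonzero $\nu\times\nu$ minor, so $\rho(M)\ge\nu$. The random matrix therefore has rank $n\nu-O(\sqrt n)$ with high probability, over every field. In particular, the code it defines has asymptotic rate equal to its design rate $1-c/d$ if and only if the rows of $(b_{ij})$ can be matched to distinct columns.

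\begin{thebibliography}{CEGHR23}

\bibitem[ABS23]{ABS23} T. Austin, L. Bowen and C. Shriver, \emph{Algebraic dynamical systems from LDPC codes satisfy a strong negation of the weak Pinsker property}, preprint, 2023.

\bibitem[ACGM20]{ACGM20} P. Ayre, A. Coja-Oghlan, P. Gao and N. M\"uller, \emph{The satisfiability threshold for random linear equations}, Combinatorica 40 (2020).

\bibitem[ASS03]{ASS03} M. Aizenman, R. Sims and S. Starr, \emph{Extended variational principle for the Sherrington--Kirkpatrick spin-glass model}, Phys. Rev. B 68 (2003), 214403.

\bibitem[BG14]{BG14} L. Bowen and Y. Gutman, \emph{A Juzvinski\u{\i} addition theorem for finitely generated free group actions}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem[Bo10a]{Bo10a} L. Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010).

\bibitem[Bo10b]{Bo10b} L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010).

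\bibitem[Bo10c]{Bo10c} L. Bowen, \emph{The ergodic theory of free group actions: entropy and the $f$-invariant}, Groups Geom. Dyn. 4 (2010).

\bibitem[CEGHR23]{CEGHR23} A. Coja-Oghlan, A. Erg\"ur, P. Gao, S. Hetterich and M. Rolvien, \emph{The rank of sparse random matrices}, Random Structures Algorithms 62 (2023).

\bibitem[Co06]{Co06} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[ES05]{ES05} G. Elek and E. Szab\'o, \emph{Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property}, Math. Ann. 332 (2005).

\bibitem[Fr15]{Fr15} J. Friedman, \emph{Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture}, Mem. Amer. Math. Soc. 233 (2015).

\bibitem[GS19]{GS19} D. Gaboriau and B. Seward, \emph{Cost, $\ell^2$-Betti numbers and the sofic entropy of some algebraic actions}, J. Anal. Math. 139 (2019).

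\bibitem[Ha16]{Ha16} B. Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. 26 (2016).

\bibitem[Ja19a]{Ja19a} A. Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. 29 (2019).

\bibitem[Ja19b]{Ja19b} A. Jaikin-Zapirain, \emph{$L^2$-Betti numbers and their analogues in positive characteristic}, in Groups St Andrews 2017 in Birmingham, Cambridge University Press, 2019.

\bibitem[Ju65]{Ju65} S. A. Juzvinski\u{\i}, \emph{Metric properties of endomorphisms of compact groups}, Izv. Akad. Nauk SSSR Ser. Mat. 29 (1965).

\bibitem[KL11]{KL11} D. Kerr and H. Li, \emph{Entropy and the variational principle for actions of sofic groups}, Invent. Math. 186 (2011).

\bibitem[Le69]{Le69} J. Lewin, \emph{Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. 145 (1969).

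\bibitem[Li12]{Li12} H. Li, \emph{Compact group automorphisms, addition formulas and Fuglede--Kadison determinants}, Ann. of Math. 176 (2012).

\bibitem[Li93]{Li93} P. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993).

\bibitem[Lu94]{Lu94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[Mo08]{Mo08} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. 19 (2008).

\bibitem[OW87]{OW87} D. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987).

\bibitem[RT12]{RT12} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms, 2012.

\bibitem[Sh23]{Sh23} C. Shriver, \emph{Typical sofic entropy and local limits for free group shift systems}, preprint, 2023.

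\end{thebibliography}

\end{document}
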